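\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}

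\title{Morava $E$-theory and derived limits in coheight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the derived limits of the tower of $E_*E$-comodules
$E_*/(p,\dots,v_{n-2},v_{n-1}^i)$ at all primes and all heights $n\geq 2$.
The main step is a decompletion theorem for the action of the Morava
stabilizer group on the Drinfeld tower in characteristic $p$. As an
application, we show that the algebraic chromatic splitting conjecture, and
the strong chromatic splitting conjecture in coheight one, hold if and only
if $p>n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $E$ be a Lubin--Tate spectrum of height $n\geq 2$. This paper, which has
two parts, computes the derived completion of the comodule $E_*$ modulo the
ideal $I=(p,v_1,\dots,v_{n-2})$. In the first part, we prove that the
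cohomology of the Morava stabilizer group with coefficients in a certain tower
of local fields is unchanged by completion. In the second part, we combine this
with a recent calculation for the completed tower, and find the exact range in
which chromatic splitting holds in coheight one.

\subsection*{Main results}

Passing from the $E$-local sphere to the $K(n)$-local one is a completion, and
it creates new classes at lower heights. Barthel and Pstr\k{a}gowski \cite{BP}
study these through the derived limits $\varprojlim^s E_*/\mathfrak{m}^i$ in
$E_*E$-comodules, which form the second page of a spectral sequence converging
to $E_*L_{K(n)}S^0$. They compute these limits for $s=0$ at every height, and
for every $s$ at height one \cite[Theorems E and F]{BP}.

At greater heights, the analogue of the second calculation concerns the
reduction modulo $I$,
\[
\cL^s:=\textstyle\varprojlim^s_{E_*E}E_*/(I,v_{n-1}^i).
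\]
Hopkins' \emph{algebraic chromatic splitting conjecture} \cite[\S14]{BP}
predicts that if $p$ is large, then $\cL^0=E_*/I$ and
$\cL^1=v_{n-1}^{-1}E_*/I$, realized by the unit $\iota$ and the
Devinatz--Hopkins class $\zeta$, and that the other $\cL^s$ vanish.

To state our answer, put $h=n-1$ and let $\Gamma$ be the Honda formal group of
height $h$. An even comodule which is killed by $I$ and on which $v_h$ is
invertible is the same as a smooth semilinear representation of the stabilizer
group $\G_h$. Its rank over $v_h^{-1}E_*/I$ is the dimension of the
representation, and we use the same symbol for both. Let $\omega$ be the
cotangent line of $\Gamma$. Let $V=\Lie(\Gamma^\vee)$ be the Lie algebra of
the dual $p$-divisible group, which has dimension $n-2$.

\begin{thma}[\ref{thm:main}]
For all $p$ and all $n\geq2$, we have $\cL^0\cong E_*/I$, and $v_{n-1}$ acts
invertibly on $\cL^s$ for $s>0$.
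\begin{enumerate}
\item If $p$ is odd and $s>0$, then $\cL^s\cong W^s\oplus W^{s-1}$, where
\begin{align*}
W^i&=\Lambda^iV && \text{for } 0\leq i\leq n-2 \text{ with } (p-1)\mid i,\\
W^{2n-1-i}&=\omega^{-1}\otimes\Lambda^{i-1}V^*
 && \text{for } 1\leq i\leq n-1 \text{ with } (p-1)\mid i,
\end{align*}
and all other $W^s$ are zero.
\item If $p=2$, the rank of $\cL^s$ is the coefficient of $q^s$ in
$(1+q)^{n-1}(1+q+\dots+q^n)$.
\end{enumerate}
In particular, the algebraic chromatic splitting conjecture holds if and only
if $p>n$.
\end{thma}

For example, at $p=3$ and $n=4$ the ranks of $\cL^0,\dots,\cL^6$ are
$1,1,1,1,0,2,2$.

The same bound governs the topological problem. For odd $p$, let $Y$ be the
\emph{half sphere}, the $\Z_p$-Galois extension of $L_{K(n)}S^0$ defined by the
reduced norm.

\begin{thmb}[\ref{thm:top}]
Let $n\geq2$.
\begin{enumerate}
\item If $p>n$, then the unit $S^0\to Y$ and the map
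$(\iota,\zeta)\colon S^0\oplus S^{-1}\to L_{K(n)}S^0$ are
$K(n-1)$-equivalences.
\item If $p\leq n$, then $K(n-1)_*L_{K(n)}S^0$ has dimension greater than two.
Hence $L_{K(n-1)}L_{K(n)}S^0$ is not equivalent to
$L_{K(n-1)}(S^0\oplus S^{-1})$.
\item If $p$ is odd, and either $n\leq p^{p-1}$ or $(p-1)\nmid 2(n-1)$, then
this dimension is $2\sum_{j\geq0}\binom{n-1}{j(p-1)}$.
\end{enumerate}
\end{thmb}

The first part proves the half sphere conjecture of Barthel, Mann, Ray,
Schlank, Senger, Weinstein and Zhou \cite[Conjecture 1.1.1]{BMR} in its full
range, and the second shows that this range cannot be enlarged.

Several cases were known. At height two, the splitting follows from work of
Shimomura and Yabe \cite{SY} for $p\geq5$. It is due to Goerss, Henn and
Mahowald \cite{GHM} for $p=3$, and in corrected form to Beaudry, Goerss and
Henn \cite{BGH} for $p=2$. In \cite{BMR}, the map $(\iota,\zeta)$ is shown to
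have a $K(n-1)$-local retraction when $(p-1)\nmid(n-1)$.

The closest results are two preprints of OpenAI. The cohomology groups behind
Theorem A are computed for $p>n+1$ in \cite{O1}, which also treats all lower
heights, and for $p=n=3$ in \cite{O2}. In particular, \cite{O1} gives both
splitting statements for $p>n+1$. A third preprint \cite{O3} disproves weak
splitting at height $p$ for $p\geq5$ and at height $p+1$ for $p\geq7$. As far as
we know, Theorem A is new for all other pairs with $n\geq3$ and $p\leq n+1$.

Our main external input is the calculation in \cite{BMR} of the cohomology of
the stabilizer group $\bS_n$ with coefficients in a perfectoid field. The
derived limits involve a dense subfield of it, and completion does change the
answer. We separate the difference into two steps. The first is to adjoin the
torsion points of the formal group to $F=E_0/I[u_{n-1}^{-1}]$, which gives a
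tower of local fields $F_b$ with union $F_\infty$. This is a torsor under a
group scheme, whose cohomology produces the exterior powers in Theorem A. The
second step is to complete, and we show that it has no effect.

\begin{thmc}[\ref{thm:decompletion}]
Let $\omega_H$ be the cotangent line of the formal group over $F$. For all $p$,
all $n\geq2$ and all $i\in\Z$,
\[
\textstyle\varinjlim_b\rH^*_{\mathrm{cts}}(\bS_n,F_b\otimes\omega_H^i)\cong
\rH^*_{\mathrm{cts}}(\bS_n,\widehat F_\infty\otimes\omega_H^i).
\]
\end{thmc}

Torsors of splittings and their distribution operators are also used in
\cite{O1,O2}, where decompletion is deduced from a finiteness theorem proved
with the Cartier operator. Our proof of Theorem C needs no finiteness, and is
modelled on Tate's method \cite{Ta}. Small elements of $\bS_n$ act on the tower
approximately by translations, and we show that there are enough of them to
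interpolate all translations.

We do not treat the heights below $n-1$, so the limits
$\varprojlim^sE_*/\mathfrak m^i$ are determined here only after derived
reduction modulo $I$. We also do not determine the dimension in Theorem B
outside the stated cases.

\subsection*{Outline of document}

In \S\ref{sec:limits} we express the derived limits as group cohomology. The
interpolation estimate is proved in \S\ref{sec:translations}, and Theorem C in
\S\ref{sec:decompletion}. The second part consists of \S\ref{sec:cohomology},
which proves Theorem A, and \S\ref{sec:topology}, which proves Theorem B.

\part{Decompletion}

\section{Derived limits and the Gross--Torii field}\label{sec:limits}

In this section we fix notation and adapt the description of derived limits
given in \cite[\S12]{BP} to the comodule $E_*/I$.

\begin{notation}
Let $k=\F_{p^{nh}}$, and let $E$ be the Lubin--Tate spectrum of the Honda law
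of height $n$ over $k$. The category of comodules does not depend on this choice
\cite{HS}. We write $\cO_D$ for the endomorphism ring of this law, and put
$G=\bS_n=\cO_D^\times$ and $\G_n=G\rtimes\Gal(k/\F_p)$. The groups $\bS_h$ and
$\G_h$ are defined in the same way using $\Gamma$. Automorphisms always act by
transport of structure.

Let $R=E_0/I=k[[u]]$ and $F=k((u))$, with valuation $\nu(u)=1$. The formal
group law $H$ over $R$ can be chosen so that
\[
[p](y)=uy^{p^h}+_Hy^{p^n}.
\]
Let $L$ classify isomorphisms $\Gamma\cong H$ over $F$. This is a Galois
extension of $F$ with group $\bS_h$, and it has a commuting action of $G$
\cite{Gr,To}.
\end{notation}

\begin{warning}
If $M$ is a union of finite-dimensional $F$-vector spaces with continuous
semilinear $G$-action, such as $L$, then $\rH^*(G,M)$ means the colimit of their
continuous cohomology groups. This is an exact $\delta$-functor, which may differ
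from the continuous cohomology of the completion $\widehat M$.
\end{warning}

\begin{proposition}\label{prop:limits}
Let $X$ be the derived limit of the comodules $E_*/(I,v_h^i)$. Then $v_h$ acts
invertibly on the cofibre of $E_*/I\to X$, and $v_h^{-1}\cL^s$ corresponds to
the $\G_h$-representation $\rH^s(G,L)$.
\end{proposition}

\begin{proof}
The first claim holds because $E_*/I\to X$ is an equivalence modulo $v_h$.

Even comodules killed by $I$ are quasi-coherent sheaves on the stack
$\mathcal Z$ of formal groups of height $h$ or $n$, which has $\Spec R$ as a flat
cover. The complex of \cite[\S11.3]{BP} computing $X$ only involves $E_*E/I$, so
we may form $X$ on $\mathcal Z$. Tensoring with a vector bundle $\mathcal N$ on
$\mathcal Z$ commutes with limits. Hence Morava's change of rings theorem gives
\[
R\Gamma(\mathcal Z,\mathcal N\otimes X)\simeq
\textstyle R\varprojlim_i R\Gamma(\G_n,\mathcal N(R)/u^i)\simeq
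R\Gamma_{\mathrm{cts}}(\G_n,\mathcal N(R)).
\]

Let $x\colon\Spec k\to\mathcal Z$ be the flat affine map classifying $\Gamma$.
Since $R$ is a discrete valuation ring, the torsion-free sheaf $x_*k$ is a
filtered union of vector bundles $\mathcal N$. Cohomology on $\mathcal Z$
commutes with filtered colimits of complexes in non-negative degrees
\cite[\S12.2]{BP}. Thus $x^*X\simeq R\Gamma(\mathcal Z,x_*k\otimes X)$ is the
colimit of the complexes above.

Finally, $(x_*k)(R)=k\otimes_{\F_p}L$ is coinduced from the $G$-module $L$, and
a continuous cochain with values in a finite-dimensional subspace takes values
in a lattice. So the colimit computes $\rH^*(G,L)$.
\end{proof}

\section{Approximation by translations}\label{sec:translations}

In this section we study how small subgroups of $G$ move the torsion points of
$H$.

\begin{notation}\label{not:tower}
Choose $\xi_b\in\overline F$ with $\xi_1\neq0$ and $[p](\xi_{b+1})=\xi_b$, where
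$\xi_b=0$ for $b\leq0$. The torsion points of $H$ over $\overline F$ are the
multiples of the $\xi_b$, and
\[
\nu(\xi_b)=\frac{1}{p^{n(b-1)}(p^n-p^h)}\geq p^{-nb}\qquad(b\geq1).
\]
The defining equations are Eisenstein, so $F_b=F(\xi_b)$ has ring of integers
$R_b=k[[\xi_b]]$. For $1\leq a\leq b$, the ring
$R_b=R_a[[y]]/([p^{b-a}](y)-\xi_a)$ is an $H[p^{b-a}]$-torsor over $R_a$.

The union $F_\infty$ classifies maps $\Q_p/\Z_p\to H[p^\infty]$ which split the
connected--\'etale sequence. It is perfect, since $F_b/F$ has inseparable degree
$p^{hb}$. An element $g\in G$ acts by $g\xi_b=\widetilde g(\xi_b)$, where
$\widetilde g\colon H\to g^*H$ lifts $g^{-1}$.
\end{notation}

We work to a precision $\theta$, which is a positive integer. Let $m$ be the
least integer with $p^{hm}>\theta$, so that $p^{hm}\leq p^h\theta$, and put
$\fR=\Z_p+p^m\cO_D$.

\begin{lemma}\label{lem:rigidity}
Every $\beta\in\fR$ lifts uniquely to an endomorphism $\widetilde\beta$ of $H$
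modulo $u^{\theta+1}$. If $g^{-1}=1+p^j\beta$ with $j\geq1$, then modulo
$u^{\theta+1}$ the element $g$ acts trivially on $R$ and on $\omega_H$, and
\[
g\xi_b\equiv\xi_b+_H\widetilde\beta(\xi_{b-j}).
\]
\end{lemma}

\begin{proof}
This is Drinfeld's rigidity argument \cite[\S1.1]{Ka}. An element
$\alpha\in\cO_D$ is a power series over $k$ which is an endomorphism of $H$
modulo $u$. As $[p^m](y)$ is a series in $y^{p^{hm}}$, the composite
$[p^m]\circ\alpha$ is an endomorphism modulo $u^{p^{hm}}$. Lifts are unique by
rigidity.

Now $1+p^j\widetilde\beta$ is an automorphism of $H$ modulo $u^{\theta+1}$ which
lifts $g^{-1}$ and has derivative one. By the universal property of $E_0$, the
element $g$ is the identity on $R/u^{\theta+1}$, and $\widetilde g$ reduces to
this automorphism.
\end{proof}

For the rest of this section, we fix an integer $r$ such that
\[
\mu:=2p^{3h-r/3}\,\theta<\theta .
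\]
This condition does not depend on $\theta$. We put $l=\lfloor 2r/3\rfloor+1$ and
$c_\alpha=[p^m](\alpha(\xi_r))$ for $\alpha\in\cO_D$.

\begin{lemma}\label{lem:spacing}
We have $\nu(c_\alpha)\geq p^{-nr}\theta$ for all $\alpha$, and
$\nu(c_\alpha)\leq\mu$ for $\alpha\notin\Z_p+p^l\cO_D$.
\end{lemma}

\begin{proof}
The lower bound follows from $\nu(c_\alpha)\geq p^{hm}\nu(\xi_r)$. For the upper
bound, let $\rho(y)$ be the supremum of $\nu(y-\tau)$ over all torsion points
$\tau$. By Weierstrass preparation,
\[
\nu([p](y)-[p](\tau))=p^h\sum_{\sigma\in H[p](\overline F)}\nu(y-(\tau+_H\sigma)).
\]
There are $p$ summands. Each is at most $\rho(y)$, and at most one exceeds
$\nu(\xi_1)$. Therefore
\begin{equation}\label{eq:growth}
\rho([p](y))\leq\min\big(p^n\rho(y),\,1+p^h\rho(y)\big).
\end{equation}

Write $\alpha=a+p^i\alpha'$ with $a\in\Z_p$, $i<l$ and
$\alpha'\notin\Z_p+p\cO_D$, and put $y=\alpha'(\xi_r)$. Torsion points of order
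greater than $p^r$ have valuation less than $\nu(\xi_r)\leq\nu(y)$. The others
are of the form $[a'](\xi_r)$ with $a'\in\Z_p$. For these,
$y-_H[a'](\xi_r)\equiv(\alpha'-a')(\xi_r)$ modulo $u$, which has valuation at
most $p^{n-1}\nu(\xi_r)<1$. Hence $\rho(y)\leq\nu(\xi_{r-1})$.

Apply the first bound in \eqref{eq:growth} for up to $r-2$ steps. After that,
apply the second in the form $\rho([p](y))+1\leq p^h(\rho(y)+1)$. This gives
$\rho([p^t](y))\leq2p^{h(t-r+2)}$ for all $t\geq0$. For $t=m+i\leq m+2r/3$, the
right hand side is at most $\mu$. Modulo $u^\theta$, the point $c_\alpha$ is the
sum of $[p^{m+i}](y)$ and a torsion point. As $\mu<\theta$, the claim follows.
\end{proof}

\begin{proposition}\label{prop:interpolation}
Let $e\leq r\leq j$, and suppose that $\phi\in R_j[[y]]$ satisfies
$\phi(\widetilde\beta(\xi_r))\equiv0$ modulo $u^\theta$ for all $\beta\in\fR$.
Then the coefficients of the remainder of $\phi$ modulo $[p^e](y)$ have
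valuation at least $\theta-p^{ne}\mu$.
\end{proposition}

\begin{proof}
The map $\alpha\mapsto c_\alpha$ is a homomorphism $\cO_D\to H(R_r/u^\theta)$.
Divide its image by the subgroup of points of valuation greater than $\mu$, and
choose a set of representatives $\mathcal P\ni0$ among the $c_\alpha$. By Lemma
\ref{lem:spacing} and $n^2-1\geq3n/2$,
\[
\#\mathcal P\geq p^{(n^2-1)l}>p^{nr}.
\]
So $\pi(y)=\prod_{c\in\mathcal P}(y-c)$ satisfies $\nu(\pi'(0))\geq\theta$. Since
$\mathcal P$ represents a group, $\nu(\pi'(c))=\nu(\pi'(0))$ for all
$c\in\mathcal P$. Weierstrass division and Lagrange interpolation give
\[
\phi(y)=\pi(y)\phi_1(y)+\sum_{c\in\mathcal P}\phi(c)\frac{\pi(y)}{(y-c)\pi'(c)},
\qquad\phi_1\in R_j[[y]].
\]

Suppose that $y\in\overline F$ has $\nu(y)\geq\mu$. For every non-zero
$c\in\mathcal P$, both $y$ and $y-c$ have valuation at least $\nu(c)$. Hence each
$\pi(y)/(y-c)$, with $c\in\mathcal P$, has valuation at least $\nu(\pi'(0))$. It
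follows that $\nu(\phi(y))\geq\theta$. The same argument applies to
$\phi(\tau+_Hy)$ for any multiple $\tau$ of $\xi_r$. Thus $\nu(\phi)\geq\theta$
on each of the discs $\nu(y-\tau)\geq\mu$.

Let $\tau_0,\tau_1,\dots$ be the $p^{ne}$ roots of $[p^e](y)$, listed with
multiplicity. By Newton's formula, the remainder is
$\sum_i\phi[\tau_0,\dots,\tau_i]\prod_{t<i}(y-\tau_t)$, where the coefficients
are divided differences. We claim that a divided difference at any $i+1$ of
these nodes has valuation at least $\theta-i\mu$. If the nodes lie in a single
disc, this is the Cauchy estimate. Otherwise two of them satisfy
$\nu(\tau-\tau')<\mu$, and the claim follows by induction from the recursion
which divides by $\tau-\tau'$.
\end{proof}

For $j\geq1$, consider the following normal subgroups of $G$ and their quotient:
\[
G'=1+p^j\fR,\qquad G''=1+p^{m+2j}\cO_D,\qquad Q=G'/G''.
\]
The group $Q$ is finite abelian. By Lemma \ref{lem:rigidity}, it acts on
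$R_b/u^\theta$ whenever $b\leq2j$.

\begin{corollary}\label{cor:annihilation}
Let $e\leq r\leq j$ and $b=j+r$. If $z\in R_j$ has $\nu(z)\geq p^{ne}\mu$, then
the group scheme $H[p^e]$ acts trivially on $z\cdot\rH^*(Q,R_b/u^\theta)$.
\end{corollary}

\begin{proof}
Let $S=R_j/u^\theta$, and let $\mathcal D$ be the $S$-linear dual of the ring of
functions on $H[p^r]_S$. This is a commutative algebra, which acts on the torsor
$R_b/u^\theta$. By Lemma \ref{lem:rigidity}, the group $Q$ acts trivially on $S$,
and on $R_b/u^\theta$ through translation by the points
$\widetilde\beta(\xi_r)\in H[p^r](S)$. As $Q$ is abelian, these translations act
trivially on $\rH^*(Q,R_b/u^\theta)$. So this group is killed by the $S$-span
$\mathfrak a\subseteq\mathcal D$ of the elements $[\widetilde\beta(\xi_r)]-[0]$.

Let $\delta\in\mathcal D$ lie in the augmentation ideal of $H[p^e]$. If a
function $\phi$ is orthogonal to $\mathfrak a$, then Proposition
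\ref{prop:interpolation} applies to a lift of $\phi-\phi(0)$ and gives
$z\delta(\phi)=0$. Since $S$ is self-injective, $\mathfrak a$ is equal to its
double orthogonal. Therefore $z\delta\in\mathfrak a$.
\end{proof}

\section{Decompletion of the Drinfeld tower}\label{sec:decompletion}

In this section we prove Theorem C. We first show that a cohomology class can be
moved one level down the tower, with a small loss of precision. We then sum the
losses.

\begin{lemma}\label{lem:multiplication}
Let $B$ be a finite locally free commutative group scheme over an
$\F_p$-algebra, and let $M$ be a module with trivial action. Then $[p^d]^*$ is
zero on $\rH^t(B,M)$ for $0<t<p^d$.
\end{lemma}

\begin{proof}
Put $q=p^d$, and let $\pi_i$ be the endomorphism of $B^q$ which sets the $i$-th
coordinate to zero. Pull back along the sum $B^q\to B$, apply the projection
$\prod_i(1-\pi_i^*)$, and restrict to the diagonal. The resulting operator is
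$\sum_i(-1)^i\binom qi[q-i]^*=[q]^*\pm[0]^*=[q]^*$.

By the Eilenberg--Zilber theorem, the projection factors through the cohomology
of $M\otimes\overline C^{\otimes q}$, where $\overline C$ is the part of the
normalized cobar complex of $B$ in positive degrees. This vanishes in degrees
less than $q$.
\end{proof}

\begin{notation}
Fix $i\in\Z$, and put $M_b=F_b\otimes\omega_H^i$ for $b\leq\infty$. We filter
these modules by valuation, using a generator of $\omega_H^i$ over $R$, and we
give quotients the image filtration. For $x\in\mathbb R$, let
\[
M[x]=M^{\geq x}/M^{\geq x+\theta}.
\]
This is a discrete $G$-module. There are natural maps $M[x]\to M[x-\epsilon]$
for $\epsilon\geq0$.
\end{notation}

\begin{proposition}\label{prop:step}
For every $s$ there are constants $N$, $C$ and $a_0$ such that, for all
$a\geq a_0$, all $\theta$ and all $x$, the map
\[
(M_{a+N+1}/M_a)[x]\to(M_{a+2N+1}/M_{a+N})[x-Cp^{-a/6}\theta]
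\]
is zero on $\rH^t(G,-)$ for $t\leq s$.
\end{proposition}

\begin{proof}
Choose $d$ with $p^d>s+1$, and put $N=(s+1)^3d$, $e=N+1$ and
$j=\lceil a/2\rceil+e$. We consider levels $b$ with $a+e\leq b\leq a+2e$. For
large $a$ we have $j\leq a$, and $r=b-j$ satisfies
$e\leq\lfloor a/2\rfloor\leq r\leq j$ and $\mu<\theta$. Let $z$ be the smallest
power of $\xi_j$ to which Corollary \ref{cor:annihilation} applies for all these
$b$. Then $\nu(z)\leq C'p^{-a/6}\theta$, with $C'$ independent of $a$ and
$\theta$.

After lowering $x$ by at most $\nu(\xi_j)\leq p^{-a}$, we may assume that $x$
lies in the value group of $F_j$. It is then enough to show that the composite of
$(s+1)^3$ consecutive maps
\begin{equation}\label{eq:step}
(M_b/M_{b-e})[x]\to(M_{b+d}/M_{b+d-e})[x-\nu(z)]
\end{equation}
is zero on $\rH^{\leq s}(G,-)$. We use the following observation three times. If
maps of first quadrant spectral sequences vanish on the second page in total
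degrees at most $s$, then a composite of $s+1$ of them vanishes on the abutment
in these degrees.

Write $\overline R_b=R_b/u^\theta$. By Lemma \ref{lem:rigidity}, a power of
$\xi_j$ times a generator of $\omega_H^i$ identifies the source of
\eqref{eq:step} with $\overline R_b/\overline R_{b-e}$ as a $G'$-module. The map
\eqref{eq:step} becomes multiplication by $z$ followed by the inclusion.

Let $B=H[p^e]$, regarded over $R_j/u^\theta$. As $\overline R_b$ is a $B$-torsor
over $\overline R_{b-e}$, the part of the cobar complex $C^*(B,\overline R_b)$ in
positive degrees resolves $\overline R_b/\overline R_{b-e}$. Put
$A^t=\rH^t(Q,\overline R_b)$. We obtain a spectral sequence converging to
$\rH^*(Q,\overline R_b/\overline R_{b-e})$, with
\[
E_2^{0,t}=Z^1(B,A^t),\qquad E_2^{w,t}=\rH^{w+1}(B,A^t)\quad(w>0).
\]
The inclusion $\overline R_b\subseteq\overline R_{b+d}$ is equivariant along
$[p^d]\colon B\to B$. By Corollary \ref{cor:annihilation}, multiplication by $z$
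maps $A^t$ to a submodule with trivial $B$-action, and for such a module
$Z^1=\rH^1$. By Lemma \ref{lem:multiplication}, the map \eqref{eq:step} is
therefore zero on $E_2$ in total degrees at most $s$. So a composite of $s+1$ of
these maps is zero on $\rH^{\leq s}(Q,-)$.

The group $G''$ is uniform and acts trivially on our modules. Its mod $p$
cohomology is exterior on $\Hom(G'',\F_p)$ \cite{La}, on which $G'$ acts
trivially. The Hochschild--Serre spectral sequence for $G''\subseteq G'$ thus has
second page $\rH^*(Q,-)\otimes\rH^*(G'',\F_p)$. So a composite of $(s+1)^2$ maps
is zero on $\rH^{\leq s}(G',-)$. The maps \eqref{eq:step} are $G$-equivariant, and
the spectral sequence for $G'\subseteq G$ finishes the proof.
\end{proof}

\begin{theorem}\label{thm:decompletion}
The map $\rH^*(G,M_\infty)\to\rH^*(G,\widehat M_\infty)$ is an isomorphism.
\end{theorem}

\begin{proof}
Put $T_a=\widehat M_\infty/M_a$. The finite-dimensional subspace $M_a$ has a closed
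complement, so it is enough to show that $\varinjlim_a\rH^s(G,T_a)=0$. Take $a$
so large that Proposition \ref{prop:step} applies and
$\sum_{a'\geq a}Cp^{-a'/6}\leq1/18$. We first claim that
\begin{equation}\label{eq:null}
\rH^t(G,T_a[x])\to\rH^t(G,T_{a+N}[x-\theta/18])
\end{equation}
is zero for all $t\leq s$, all $\theta$ and all $x$.

Since $T_a[x]$ is the union of the discrete modules $(M_b/M_a)[x]$, any class
comes from some level $b$. Suppose that $b>a+N$, and put $a'=b-N-1$ and
$x'=x-Cp^{-a'/6}\theta$. By Proposition \ref{prop:step}, the class vanishes in
$(M_{b+N}/M_{b-1})[x']$. Its image in $(M_{b+N}/M_a)[x']$ therefore comes from
$(M_{b-1}/M_a)[x']$. Repeating this, we reach level $a+N$ with a total loss of at
most $\theta/18$. This proves the claim, which also holds with $a+N$ in place of
$a$.

Now let $f$ be a continuous $s$-cocycle with values in $T_a$. Choose a positive
even integer $\theta_0$ with $\nu(f)\geq-\theta_0$, and put
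$\theta_t=2^t\theta_0$. Applying \eqref{eq:null} to the interval
$[-\theta_t,\theta_t)$ gives cochains $w_t$ with values in $T_{a+N}$ such that
\[
\nu(w_t)\geq-2\theta_t,\qquad\nu(f-\partial w_t)\geq\theta_t/2.
\]
The difference $w_{t+1}-w_t$ defines a cocycle on the interval
$[-4\theta_t,\theta_t/2)$. Applying \eqref{eq:null} again, in degree $s-1$, gives
cochains $y_t$ with values in $T_{a+2N}$ such that
$\nu(w_{t+1}-w_t-\partial y_t)\geq\theta_t/4$. Hence
\[
w=w_0+\sum_{t\geq0}(w_{t+1}-w_t-\partial y_t)
\]
converges, and $\partial w=f$ in $T_{a+2N}$.
\end{proof}

\part{Chromatic splitting in coheight one}

\section{Cohomology of the Gross--Torii field}\label{sec:cohomology}

In this section we compute $\rH^*(G,L)$ and deduce Theorem A.

\begin{notation}
The ring $\LL=F_\infty\otimes_FL$ classifies isomorphisms
$\Gamma[p^\infty]\oplus\Q_p/\Z_p\cong H[p^\infty]$. It is a torsor over $L$
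under the affine group scheme
\[
P=T\rtimes\Z_p^\times,\qquad
T=\Hom(\Q_p/\Z_p,\Gamma)=\varprojlim\Gamma[p^b],
\]
and this action commutes with $G$. The ring $L'=\LL^T$ classifies
trivializations of the connected part and of the \'etale quotient, and $\LL$ is
its perfection. We write $SG$ for the kernel of the reduced norm
$\Nrd\colon G\to\Z_p^\times$.
\end{notation}

The following is \cite[Theorem D and \S1.4]{BMR}. It is stated there for the
field $\widehat L$ and the group $SG$, and part (1) translates between the two
forms.

\begin{theorem}[Barthel--Mann--Ray--Schlank--Senger--Weinstein--Zhou]
\label{thm:bmr}
Let $p$ be any prime and $n\geq2$.
\begin{enumerate}
\item The \'etale quotient of $H[p^\infty]$ is constant over $L$, and $G$ acts
on its Tate module through $\Nrd$, up to inversion. Thus $L'$ and
$\widehat\LL$ are coinduced from the $SG$-modules $L$ and $\widehat L$.
\item The quotient $\Omega=\operatorname{Spd}(\widehat\LL)/G$ is the space of
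nowhere split extensions $0\to\cO\to\mathcal E\to\cO(1/h)\to0$ on the
Fargues--Fontaine curve. For $Z=\Q_{p^h}$ and $C$ a complete algebraically
closed extension of $\Q_p$, we have
$\Omega_C\cong(\mathbb A^1_C\setminus Z)/Z$.
\item The group $\rH^s(G,\widehat\LL)=\rH^s(\Omega,\cO)$ is $k$ for $s=0$, is a
line $\chi$ for $s=n$, and is zero otherwise.
\end{enumerate}
\end{theorem}

Our result depends on the sign of the character on $\chi$, so we derive it in our
conventions. Recall that a character of $\bS_h$ with values in $k$ is determined
by its restriction to the Teichm\"uller subgroup $\F_{p^h}^\times$.

\begin{lemma}\label{lem:character}
An element $(\lambda,a)\in\F_{p^h}^\times\times\Z_p^\times$ acts on $\chi$ by
$\lambda^{1+p+\dots+p^{h-1}}a^{-h}$.
\end{lemma}

\begin{proof}
Pullback to $\Omega_C$ is injective on $\cO$-cohomology. Indeed, restrict further
to the $G$-stable affinoid with ring $\widehat\LL\,\widehat\otimes_kC^\flat$. A
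$k$-linear retraction $C^\flat\to k$ which kills the maximal ideal then gives a
retraction on cochains. So $\chi$ spans a Frobenius-stable $C^\flat$-line. By the
Artin--Schreier sequence, this line is spanned by the image of a class in
$\rH^n(\Omega_C,\F_p)$.

The bundle $\cO(-1/h)$ is the pushforward of $\cO(-1)$ from the curve attached to
$Z$, and the description of $\Omega_C$ comes from a $Z$-linear isomorphism
$\rH^1(\cO(-1))\cong\mathbb A^1_C/Z$. Hence $(\lambda,a)$ acts on $\Omega_C$ as
multiplication by $a\lambda^{-1}$.

The mod $p$ cohomology of $\mathbb A^1_C\setminus Z$ consists of $\F_p$ in degree
zero and the measures on $Z$ in degree one \cite{Dr,CDN}. This identification is
given by residues, and is equivariant for affine maps. The module of measures is
coinduced from $\F_p[[\cO_Z]]$. By Poincar\'e duality for $\cO_Z\cong\Z_p^h$,
\[
\rH^n(\Omega_C,\F_p)\cong\rH^h(\cO_Z,\F_p[[\cO_Z]])\cong\Lambda^h\Hom(\cO_Z,\F_p).
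\]
Multiplication by a unit acts on this line by the inverse of its norm.
\end{proof}

\begin{proposition}\label{prop:perfect}
The map $\rH^*(G,\LL)\to\rH^*(G,\widehat\LL)$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $U\subseteq\bS_h$ be open and normal. The simple $k$-representations of
$\bS_h$ are the powers of $\omega$. By Galois descent, $L^U$ therefore has a
finite $G$-equivariant filtration with quotients $F\otimes\omega_H^i$. Theorem
\ref{thm:decompletion} and the five lemma give
\[
\rH^*(G,F_\infty\otimes_FL^U)\cong\rH^*(G,\widehat F_\infty\otimes_FL^U).
\]

Since $\widehat F_\infty$ is perfectoid, the complex $C^*(U,\widehat\LL)$ is a
resolution of $\widehat F_\infty\otimes_FL^U$. It consists of $F$-Banach spaces,
so it splits. The groups $\rH^*(G,\widehat\LL)$ are finite. By the open mapping
theorem for Polish groups, the differentials of $C^*(G,\widehat\LL)$ have closed
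image and admit continuous sections on it. The double complex of cochains thus
gives a spectral sequence
\[
\rH^w(U,\rH^t(G,\widehat\LL))\implies\rH^{w+t}(G,\widehat F_\infty\otimes_FL^U).
\]
The terms with $w>0$ vanish in the colimit over $U$, which gives the result.
\end{proof}

\begin{theorem}\label{thm:half}
There are $\G_h\times\Z_p^\times$-equivariant isomorphisms
\[
\rH^s(G,L')\cong
\begin{cases}
\Lambda^sV&\text{if }0\leq s\leq n-2,\\
\chi\otimes\Lambda^{s-n}V&\text{if }n\leq s\leq2n-2,\\
0&\text{otherwise,}
\end{cases}
\]
where $a\in\Z_p^\times$ acts on $V$ as multiplication by $a$.
\end{theorem}

\begin{proof}
Faithfully flat descent along $L'\to\LL$ gives a spectral sequence
\[
\rH^w(T,\rH^t(G,\LL))\implies\rH^{w+t}(G,L').
\]
By Proposition \ref{prop:perfect}, its only rows are $t=0$ and $t=n$. Frobenius is
bijective on $\rH^n(G,\LL)=\chi$, and a Frobenius power of any class comes from
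$L'$. Hence $T$ acts trivially on $\chi$.

If $h=1$, then $T$ is of multiplicative type and $V=0$. If $h>1$, then
representations of $T$ are torsion modules over the ring of functions
$k[[x_1,\dots,x_{h-1}]]$ on the formal group $\Gamma^\vee$. In both cases
\[
\rH^*(T,k)\cong\Lambda^*V,\qquad V=\Hom(T,\G_a)=\Lie(\Gamma^\vee).
\]
An element $a$ acts on $T$ by $a^{-1}$, and so on $V$ by $a$. As $\dim V=n-2$,
there is no room for differentials or extensions.
\end{proof}

The Hodge sequence of the Dieudonn\'e module of $\Gamma$ shows that
\begin{equation}\label{eq:weights}
V\cong\omega^p\oplus\omega^{p^2}\oplus\dots\oplus\omega^{p^{h-1}}
\end{equation}
as a representation of $\F_{p^h}^\times$, where $\lambda$ acts on $\omega$ by
$\lambda^{-1}$. By Lemma \ref{lem:character}, it follows that
$\chi\otimes\det V\cong\omega^{-1}$ as representations of $\bS_h$. By Hilbert's
Theorem 90, the same is true for $\G_h$.

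\begin{theorem}\label{thm:main}
If $p$ is odd, then $\rH^s(G,L)\cong W^s\oplus W^{s-1}$. If $p=2$, then
$\rH^*(G,L)$ has Poincar\'e series $(1+q)^{n-1}(1+q+\dots+q^n)$. Consequently,
Theorem A holds.
\end{theorem}

\begin{proof}
Suppose that $p$ is odd. The group $\Z_p^\times$ acts on $\Lambda^iV$ by $a^i$,
and on
\[
\chi\otimes\Lambda^{h-i}V\cong\omega^{-1}\otimes\Lambda^{i-1}V^*
\]
by $a^{-i}$. The latter term lies in degree $2n-1-i$. Hence
$\rH^*(G,L')^{\mu_{p-1}}=W^*$, and $1+p\Z_p$ acts trivially. Galois descent along
$L\to L'$ gives exact sequences
\[
0\to W^{s-1}\to\rH^s(G,L)\to W^s\to0.
\]
At most one of the outer terms is non-zero, because $W^*$ lies in even degrees at
most $n-2$ and in odd degrees at least $n$.

Now let $p=2$. The group $\Z_2^\times$ acts trivially on $V$, so the
homomorphisms $T\to\G_a$ extend to $P$. By the Leray--Hirsch theorem,
$\rH^*(P,k)$ is free over $\rH^*(\Z_2^\times,k)=k[x]\otimes\Lambda(\zeta)$ on a
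basis of $\Lambda^*V$. Here $x$ is the sign character modulo $4$. Descent along
$L\to\LL$ gives a Gysin sequence
\[
\dots\to\rH^{s-n-1}(P,k)\xrightarrow{\ \mathbf e\ }\rH^s(P,k)\to\rH^s(G,L)\to\dots
\]
of $\rH^*(P,k)$-modules. By Theorem \ref{thm:bmr}(1), the class $x$ maps to the
image of $x\circ\Nrd\in\rH^1(G,\F_2)$.

We claim that this image is nilpotent. The only non-trivial elementary abelian
$2$-subgroup of $G$ is $\{\pm1\}$. If $n$ is even, then $x\circ\Nrd$ vanishes on
it, and so is nilpotent by Quillen's theorem \cite[\S13]{Qu}. If $n$ is odd, then
$G=\{\pm1\}\times G^+$, where $G^+$ has no $2$-torsion and so has finite
cohomological dimension. The element $-1\in G$ acts on $L$ as the Galois
automorphism $-1\in\bS_h$. Thus $\rH^*(G,L)=\rH^*(G^+,L^{\pm1})$ is bounded,
which proves the claim.

It follows that $\mathbf e$ becomes bijective after inverting $x$. As $x$ is not a
zero divisor, $\mathbf e$ is injective. So $\rH^*(G,L)=\rH^*(P,k)/\mathbf e$, with
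Poincar\'e series $(1-q^{n+1})(1+q)^{n-1}/(1-q)$.

In all cases $\rH^0(G,L)=k$. By Proposition \ref{prop:limits}, we get
$\cL^0=E_*/I$, and $\cL^s$ corresponds to $\rH^s(G,L)$ for $s>0$. The total rank
is $2\sum_j\binom{n-1}{j(p-1)}$ for odd $p$, and $(n+1)2^{n-1}$ for $p=2$. It
equals two exactly when $p>n$. In that case $\rH^1(G,L)$ is spanned by the class
inflated along $\Nrd$, which detects $\zeta$ \cite[\S8]{DH}.
\end{proof}

\begin{remark}
For $p=n=3$, we obtain lines in degrees $0,1,3,4$, of which the last two carry the
norm character. This agrees with \cite{O2}. For $p=n=2$, the Poincar\'e series
$(1+q)(1+q+q^2)$ matches the two spheres and two Moore spectra found in
\cite{BGH}.
\end{remark}

\section{The $K(n-1)$-homology of the $K(n)$-local sphere}\label{sec:topology}

In this final section we prove Theorem B. For odd $p$, put
$G^0=\Nrd^{-1}(\mu_{p-1})$. The half sphere $Y$ is the homotopy fixed point
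spectrum of $G^0\rtimes\Gal(k/\F_p)$ acting on $E$. By \cite[\S8]{DH}, there is a
fibre sequence
\begin{equation}\label{eq:half}
L_{K(n)}S^0\to Y\xrightarrow{\ \psi-1\ }Y,
\end{equation}
and $\zeta$ is the image of the unit under its boundary map.

\begin{lemma}\label{lem:ss}
There is a strongly convergent spectral sequence
\[
E_2^{s,2t}=(\rH^s(G,L)\otimes\omega^t)^{\F_{p^h}^\times}\implies
k\otimes K(h)_{2t-s}L_{K(n)}S^0,
\]
concentrated in even internal degrees. For odd $p$, there is a similar one for $Y$,
with $W^s$ in place of $\rH^s(G,L)$.
\end{lemma}

\begin{proof}
Let $X$ be $L_{K(n)}S^0$ or $Y$. The tower of partial totalizations of
$L_{K(n)}(E^{\otimes\bullet+1}\otimes X)$ is pro-constant with value $X$
\cite[Proposition 10.10]{Ma}. It remains so after tensoring with $K(h)$, which
gives a strongly convergent spectral sequence.

The homotopy groups of the terms are the continuous functions with values in $E_*$
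on $\G_n^s$, or on $\G_n^s\times G/G^0$ \cite{DH}. These are flat over $E_*$, so
their $K(h)$-homology is obtained by tensoring with $K(h)_*E$ over $E_*$. By
Landweber exactness,
\[
k\otimes K(h)_{2t}E\cong(k\otimes_{\F_p}L\otimes_k\omega^t)^{\F_{p^h}^\times},
\]
and the odd groups vanish. We obtain the cochain complexes of the proof of
Proposition \ref{prop:limits}, which compute $\rH^*(G,L)$ and $\rH^*(G^0,L)$
respectively. By Theorem \ref{thm:bmr}(1), the latter is
$\rH^*(G,L')^{\mu_{p-1}}=W^*$.
\end{proof}

\begin{theorem}\label{thm:top}
Theorem B holds.
\end{theorem}

\begin{proof}
If $p>n$, then $W^*=k$. So $S^0\to Y$ is a $K(h)$-equivalence by Lemma
\ref{lem:ss}, and \eqref{eq:half} gives the claim about $(\iota,\zeta)$.

Let $p$ be any odd prime. For a finite set $J$ of non-negative integers, put
$\|J\|=\sum_{i\in J}(2p^i+1)$. By \eqref{eq:weights}, the second page for $Y$ has
a basis over $k\otimes K(h)_*$ consisting of
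\begin{enumerate}
\item classes $e_J$ of filtration $|J|$ and total degree $-\|J\|$, for
$J\subseteq\{1,\dots,h-1\}$, and
\item classes $f_{J'}$ of filtration $2h+1-|J'|$ and total degree $\|J'\|-2h-1$,
for $J'\subseteq\{0,\dots,h-1\}$ containing $0$,
\end{enumerate}
where $|J|$ and $|J'|$ are divisible by $p-1$.

The degrees of the $e_J$ are even, and those of the $f_{J'}$ are odd. For
$J\subseteq\{1,\dots,h-1\}$, the numbers $\|J\|$ are distinct and less than
$|v_h|=2(p^h-1)$. Thus all basis elements have distinct degrees modulo $|v_h|$.
Since $\psi$ acts trivially on $W^*$, it acts trivially on $K(h)_*Y$. By
\eqref{eq:half},
\[
\dim K(h)_*L_{K(n)}S^0=2\dim K(h)_*Y.
\]

By parity and filtration, a differential can only go from some $e_J$ to a multiple
of some $f_{J'}$. This requires $\|J\|+\|J'\|\equiv2h$ modulo $|v_h|$. As
$0<\|J\|+\|J'\|<|v_h|+2h$ and $2h\leq|v_h|$, we must have
\begin{equation}\label{eq:differential}
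\|J\|+\|J'\|=2h.
\end{equation}
The unit $e_\varnothing$ is a permanent cycle, so $|J|\geq p-1$. Then
\eqref{eq:differential} forces both $h>p^{p-1}$ and $(p-1)\mid2h$. In all other
cases the spectral sequence collapses. This proves (3), and also (2) when $n=p$.

If $n>p$, choose $J$ with $|J|=p-1$ and $h-1\in J$. Then $\|J\|>2h$, so $e_J$
survives together with the unit. This proves (2) for odd $p$.

Finally, let $p=2$. The second page for $L_{K(n)}S^0$ vanishes for $s>2h+1$. By the
Gysin sequence in the proof of Theorem \ref{thm:main}, the two-dimensional space
$\rH^1(\Z_2^\times,k)$ injects into $\rH^1(G,L)$. It is spanned by the classes of
quotients $\G_n\to C_2$.

Each such quotient defines a $C_2$-Galois extension of $L_{K(n)}S^0$, and so a map
to our spectral sequence from the Atiyah--Hirzebruch spectral sequence for
$K(h)^*BC_2$. In the latter, the generator in filtration one supports no
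differential of length less than $2^{h+1}-1$. Since $2^{h+1}>2h+1$, its image is a
permanent cycle. Classes of filtration at most one cannot be hit. Together with the
unit, this gives three independent classes.
\end{proof}

\begin{thebibliography}{BMR}

\bibitem[BGH]{BGH} A.~Beaudry, P.~Goerss and H.-W.~Henn, \emph{Chromatic
splitting for the $K(2)$-local sphere at $p=2$}, Geom. Topol. 26 (2022).

\bibitem[BMR]{BMR} T.~Barthel, L.~Mann, R.~Ray, T.~M.~Schlank, A.~Senger,
J.~Weinstein and X.~Zhou, \emph{On the chromatic splitting conjecture in
coheight $1$}, arXiv:2611.27879.

\bibitem[BP]{BP} T.~Barthel and P.~Pstr\k{a}gowski, \emph{Morava $K$-theory and
filtrations by powers}, arXiv:2111.06379.

\bibitem[CDN]{CDN} P.~Colmez, G.~Dospinescu and W.~Nizio\l, \emph{Integral
$p$-adic \'etale cohomology of Drinfeld symmetric spaces}, Duke Math. J. 170
(2021).

\bibitem[DH]{DH} E.~Devinatz and M.~Hopkins, \emph{Homotopy fixed point spectra
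for closed subgroups of the Morava stabilizer groups}, Topology 43 (2004).

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{Elliptic modules}, Mat. Sb. 94 (1974).

\bibitem[GHM]{GHM} P.~Goerss, H.-W.~Henn and M.~Mahowald, \emph{The rational
homotopy of the $K(2)$-local sphere and the chromatic splitting conjecture for
the prime $3$ and level $2$}, Doc. Math. 19 (2014).

\bibitem[Gr]{Gr} B.~Gross, \emph{Ramification in $p$-adic Lie extensions},
Ast\'erisque 65 (1979).

\bibitem[HS]{HS} M.~Hovey and N.~Strickland, \emph{Comodules and Landweber exact
homology theories}, Adv. Math. 192 (2005).

\bibitem[Ka]{Ka} N.~Katz, \emph{Serre--Tate local moduli}, Lecture Notes in Math.
868 (1981).

\bibitem[La]{La} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math.
IH\'ES 26 (1965).

\bibitem[Ma]{Ma} A.~Mathew, \emph{The Galois group of a stable homotopy theory},
Adv. Math. 291 (2016).

\bibitem[O1]{O1} OpenAI, \emph{Filtered chromatic splitting at generic primes},
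preprint, github.com/openai/math, September 2026.

\bibitem[O2]{O2} OpenAI, \emph{Failure of finite assembly for a chromatic overlap
at the prime three}, preprint, github.com/openai/math, September 2026.

\bibitem[O3]{O3} OpenAI, \emph{Counterexamples to weak chromatic splitting: sphere
kernels and descent exponents}, preprint, github.com/openai/math, September 2026.

\bibitem[Qu]{Qu} D.~Quillen, \emph{The spectrum of an equivariant cohomology ring
II}, Ann. of Math. 94 (1971).

\bibitem[SY]{SY} K.~Shimomura and A.~Yabe, \emph{The homotopy groups
$\pi_*(L_2S^0)$}, Topology 34 (1995).

\bibitem[Ta]{Ta} J.~Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields,
Springer, 1967.

\bibitem[To]{To} T.~Torii, \emph{On degeneration of one-dimensional formal group
laws and applications to stable homotopy theory}, Amer. J. Math. 125 (2003).

\end{thebibliography}

\end{document}
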